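\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\d{\partial}\def\eps{\varepsilon}
\def\la{\lambda}\def\ka{\kappa}\def\om{\omega}\def\La{\Lambda}
\def\ls{\lesssim}\def\HH{\mathsf H}\def\MM{\mathsf M}
\def\NN{\mathcal N}\def\TT{\mathcal T}\def\DD{\mathcal D_A}
\def\PP{\mathbb P}\def\UU{\mathbf U}\def\VV{\mathbf V}
\DeclareMathOperator{\RE}{Re}\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\diver}{div}

\title[Maxwell-Schr\"odinger up to the critical exponent]{Global well-posedness in the energy space for the non-linear Maxwell-Schr\"odinger system, up to the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
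We consider the three-dimensional Maxwell-Schr\"odinger system with the defocusing non-linearity $|u|^{\gamma-1}u$. Antonelli, Marcati and Scandone proved global well-posedness for $1<\gamma\le3$ when $u\in H^2$ and the magnetic potential lies in $H^{4/3}$. We prove unconditional global well-posedness in the energy space for all $1<\gamma\le5$, including the energy-critical case with large data. The Lorentz force of these solutions is integrable. Higher norms grow at most polynomially for $\gamma<5$, and at most exponentially for $\gamma=5$.

The main tools are linear and bilinear estimates without loss of derivatives for the magnetic Schr\"odinger flow. They come from interaction Morawetz identities, whose force term is controlled by the Stein-Tomas theorem.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Cauchy problem for the system
\begin{equation}\label{MS}
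\begin{cases}
i\d_tu=-\Delta_Au+\phi u+|u|^{\gamma-1}u\\
\square A=\PP J,\qquad \diver A=0
\end{cases}\qquad t\ge0,\ x\in\R^3.
\end{equation}
Here $\nabla_A=\nabla-iA$, $\Delta_A=\nabla_A^2$, $\phi=(-\Delta)^{-1}|u|^2$, $J=2\IM(\bar u\nabla_Au)$, and $\PP$ projects onto divergence free fields. The system models a quantum plasma coupled to its own electromagnetic field, with the power term accounting for pressure. The charge $\mathcal Q=\|u\|_{L^2}^2$ and the energy
$$\mathcal E=\int_{\R^3}|\nabla_Au|^2+\frac12\big(|\d_tA|^2+|\nabla A|^2+|\nabla\phi|^2\big)+\frac2{\gamma+1}|u|^{\gamma+1}\,dx$$
are formally conserved. As in \cite{AMS}, let $\Sigma^\sigma$ be the space of divergence free pairs in $H^\sigma\times H^{\sigma-1}$, and let $M^{s,\sigma}=H^s\times\Sigma^\sigma$. The energy is finite on all of $M^{1,1}$ exactly when $\gamma\le5$. A \emph{finite energy weak solution} on $[0,T]$ is a distributional solution with $(u,A,\d_tA)\in L^\infty([0,T];M^{1,1})$. Such solutions are weakly continuous in time.

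Without the power term, weak solutions were constructed by Guo, Nakamitsu and Strauss \cite{GNS}, and regular global solutions by Nakamura and Wada \cite{NW1,NW2}. Bejenaru and Tataru \cite{BT} then proved global well-posedness in $M^{1,1}$, with uniqueness among limits of regular solutions.

For \eqref{MS} itself, local results above the energy space are found in \cite{ADM,Gey}. The closest work to the present one is that of Antonelli, Marcati and Scandone \cite{AMS}. They proved global well-posedness in $M^{2,\sigma}$, $\frac43\le\sigma<3$, for $1<\gamma\le3$, with polynomial bounds for $2<\gamma<3$ and a bound $\exp(T^N)$ for $\gamma=3$. In \cite{AMS2} they studied weak solutions in $M^{1,\sigma}$, $\sigma>1$, for $\gamma<5$, and their quantum fluid counterpart. Both papers leave open well-posedness in the energy space, and the meaning of the Lorentz force
$$F_L=-|u|^2(\d_tA+\nabla\phi)+J\times\operatorname{curl}A$$
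at that regularity. We know of no global well-posedness result for $\gamma>3$. Our result is the following.

\begin{theorem}\label{main}
Let $\gamma\in(1,5]$. Every datum in $M^{1,1}$ gives rise to a solution of \eqref{MS} with $(u,A,\d_tA)\in C([0,\infty);M^{1,1})$. For every $T<\infty$ the following hold.
\begin{itemize}
\item[(i)] If $\gamma<5$, it is the only finite energy weak solution on $[0,T]$ with this datum. If $\gamma=5$, it is the only one with $u\in C([0,T];H^1)$, and the only one with $\mathcal E(t)\le\mathcal E(0)$ for all $t$.
\item[(ii)] Charge and energy are conserved, and the flow map is continuous from $M^{1,1}$ to $C([0,T];M^{1,1})$.
\item[(iii)] We have $u\in L^p([0,T];L^\infty)$ and $F_L\in L^p([0,T];L^1)$ for all $p<4$.
\item[(iv)] For $\sigma\in[\frac43,3)$, the flow map is continuous from $M^{2,\sigma}$ to $C([0,T];M^{2,\sigma})$, and
$$\|(u,A,\d_tA)\|_{L^\infty([0,T];M^{2,\sigma})}\le\begin{cases}C(1+T)^N&\text{if }\gamma<5,\\ Ce^{CT}&\text{if }\gamma=5.\end{cases}$$
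Here $N=N(\gamma,\sigma)$, and $C$ depends also on the datum, but not on $T$.
\end{itemize}
\end{theorem}

For $\gamma=5$ we do not prove uniqueness among weak solutions that satisfy neither condition in (i). See \cite{CHS} for recent work on the uniqueness of weak solutions when there is no field.

The estimates of \cite{AMS} lose half a derivative, and the trilinear estimates of \cite{BT} lose a factor $\la^\eps$ at frequency $\la$. A critical problem allows no loss. We avoid it by using interaction Morawetz identities \cite{CKSTT1} in the bilinear form of Planchon and Vega \cite{PV}. A magnetic version appears in \cite{CCL}, and a related pairing of wave and Schr\"odinger densities in \cite{HTZ}. The error term in these identities is the Lorentz force. We bound it by the Stein-Tomas theorem and by the Morawetz estimate itself, which closes a sublinear inequality.

Several other ideas are borrowed. Square function estimates on the time scale $\la^{-1}$, the use of $1-\Delta_A$ to change regularity, and the measurement of differences in $M^{0,1/2}$ come from \cite{BT}. Frequency dependent time intervals come from Koch and Tzvetkov \cite{KT}. For $\gamma=5$ we count concentration bubbles, in the tradition of \cite{Bou,BG}, with the theorem of \cite{CKSTT2} as a black box and an extinction lemma modelled on \cite{IP}.

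Section 2 lists the results that we quote. Section 3 proves the estimates for the magnetic flow. Section 4 treats stability and the regularity of weak solutions. Section 5 proves the a priori bound in the energy space and Theorem \ref{main}.

\section{Notation and preliminaries}
Unless stated otherwise, norms $L^qL^r$ and integrals $\iint$ refer to $I\times\R^3$, where $I$ is an interval of length $T\le1$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$ and $(g,h)=\int g\bar h$. The letters $\la,\mu,\nu,\ka,\La$ denote dyadic numbers $\ge1$, and $P_\nu$ the inhomogeneous Littlewood-Paley projections. We set
$$D=\nabla_A,\quad \HH=-\Delta_A,\quad \DD=(1+\HH)^{1/2},\quad R_\la=(1+\la^{-2}\HH)^{-1},$$
and $f(u)=|u|^{\gamma-1}u$, $\NN(u)=\phi u+f(u)$. Note that $|Df(u)|\le\gamma|u|^{\gamma-1}|Du|$. By Hardy's inequality, the map $u\mapsto\phi u$ is bounded in $H^1$, and Lipschitz in $L^2$, on bounded subsets of $H^1$.

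The weights $\om_\la(x)=\la^3\langle\la x\rangle^{-7}$ satisfy $|\nabla\om_\la|\ls\la\om_\la$ and $\om_\la*\om_\mu\ls\om_{\min(\la,\mu)}$. Moreover
\begin{equation}\label{loc}
|P_\nu g|^2+\nu^{-2}|\nabla P_\nu g|^2\ls\om_\nu*|P_\nu g|^2,\qquad |P_\nu g|^2\ls\nu^{-2}\om_\nu*|\nabla g|^2,
\end{equation}
where the second bound needs $\nu\ge2$.

Let $A\in\dot H^1$ be real and divergence free. Then $\|\DD^sg\|_2\approx\|g\|_{H^s}$ for $|s|\le2$, with constants depending on $\|\nabla A\|_2$ \cite{NW2,AMS2}. The diamagnetic inequality \cite{Sim} gives $|R_\la g|\le G_\la*|g|$, where $G_\la=\la^2e^{-\la|x|}/(4\pi|x|)$. By Cauchy-Schwarz, and by $L^{4/3}\subset H^{-3/4}$,
\begin{equation}\label{res}
|R_\la g|^2\ls\om_\la*|g|^2,\qquad \|R_\la g\|_2+\la^{-1}\|R_\la g\|_{H^1}\ls\la^{3/4}\|g\|_{4/3}.
\end{equation}

Next we recall the Strichartz estimates for the wave equation \cite{GV,KeT}. If $\frac1q+\frac1r=\frac1{\tilde q}+\frac1{\tilde r}=\frac12$ with $q,\tilde q>2$, and $t_0\in I$, then
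\begin{equation}\label{wave}
\max_{k=0,1}\|\d_t^kA\|_{L^qW^{\sigma-k-2/q,r}}\ls\|(A,\d_tA)(t_0)\|_{\Sigma^\sigma}+\|\square A\|_{L^{\tilde q'}W^{\sigma-1+2/\tilde q,\tilde r'}}.
\end{equation}
For $s\ge0$, $2<q\le6$ and $\frac1p=\frac12+\frac1q$, the current obeys
\begin{equation}\label{cur}
\begin{aligned}
\|\PP(\bar u\nabla u)\|_{W^{s,p}}&\ls\|u\|_{W^{s,q}}\|\nabla u\|_2,\\
\|A|u|^2\|_{W^{1,p}}&\ls\|\nabla A\|_2\|u\|_{H^1}\|u\|_{6q/(6-q)}.
\end{aligned}
\end{equation}
The first bound is due to \cite{NW1}, see \cite[Lemma 2.2]{AMS}. The second is H\"older's inequality.

The following lemma is a variant of the Koch-Tzvetkov argument.

\begin{lemma}\label{KT}
Let $(i\d_t+\Delta)w=h+g$ and $\mathcal K=T^{-1}\|w\|_{L^2L^2}^2+\|w\|_{L^2L^2}\|h\|_{L^2L^2}$. Then
$$\|w\|_{L^2L^6}^2\ls\mathcal K+\|g\|_{L^1L^2+L^2L^{6/5}}^2.$$
If $w$ has spatial frequency $|\xi|\approx\nu$ (or $|\xi|\ls1$ for $\nu=1$), then also
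$$\nu^{1/2}\|w\|_{L^4_xL^2_t}^2\ls\mathcal K+\|g\|_{L^1L^2}^2.$$
\end{lemma}
\begin{proof}
For $w_0$ of frequency $\nu\ge2$, Plancherel's theorem in $t$, Minkowski's inequality and the Stein-Tomas theorem \cite{Ste} give
$$\|e^{it\Delta}w_0\|_{L^4_xL^2_t}^2\ls\int r^3\Big\|\int_{S^2}e^{irx\cdot\theta}\hat w_0(r\theta)\,d\theta\Big\|_4^2dr\ls\nu^{-1/2}\|w_0\|_2^2.$$
For $\nu=1$ use Bernstein's inequality. The corresponding $L^2L^6$ bounds are those of \cite{KeT}. Cut $I$ into $n$ equal intervals. On each, apply Duhamel's formula from a time at which $\|w(t)\|_2^2$ is at most its mean. Both squared norms are subadditive in the interval, so they are controlled by $nT^{-1}\|w\|_{L^2L^2}^2+n^{-1}T\|h\|_{L^2L^2}^2$ plus the term with $g$. Optimize in $n\ge1$.
\end{proof}

Finally, we quote two well-posedness theorems.

\begin{theorem}[{\cite[Theorem 4.1, Proposition 3.5, Lemma 4.3]{AMS}}]\label{LWP}
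Let $\gamma>1$ and $\sigma\in[\frac43,3)$. Data in $M^{2,\sigma}$ give a unique maximal solution in $C([0,T_{max});M^{2,\sigma})$. It depends continuously on the data, conserves $\mathcal Q$ and $\mathcal E$, and its norm blows up if $T_{max}<\infty$. On $[0,T]$, the norms $\|(A,\d_tA)\|_{L^\infty\Sigma^\sigma}$ and $\|\d_tA\|_{L^6L^3}$ are bounded by a polynomial in $T$, $\|A\|_{L^\infty H^1}$, $\|u\|_{L^\infty H^2}$ and the norm of the datum. For such $A$, the equation $(i\d_t+\Delta_A)\psi=0$ with $H^2$ data at any time has a solution in $CH^2\cap C^1L^2$.
\end{theorem}

We call these solutions \emph{regular}.

\begin{theorem}[\cite{CKSTT2}]\label{NLS}
For $v_0\in\dot H^1(\R^3)$, the equation $(i\d_t+\Delta)v=|v|^4v$ has a global solution, unique in $C\dot H^1$. It conserves energy, and $\|v\|_{L^{10}(\R^{1+3})}\le C(\|\nabla v_0\|_2)$.
\end{theorem}

\section{A priori estimates}
In this Section the magnetic potential is prescribed. A \emph{wave density} is a function $e\ge0$ such that
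$$\d_te+\diver\mathsf p=\mathsf q,\qquad|\mathsf p|\le e,\qquad[e]:=\|e\|_{L^\infty L^1}+\|\mathsf q\|_{L^1L^1}<\infty.$$
The basic example is $e(B)=|\d_tB|^2+|\nabla B|^2$, with $\mathsf q=2\d_tB\cdot\square B$. A real divergence free field $A\in C(I;H^1)\cap C^1(I;L^2)$ is \emph{admissible} if $e(A)\le e_A$ for some wave density with $[e_A]\le\MM^2$. All potentials in this Section are admissible. Implicit constants depend on $\MM$, but not on $I$.

For $v\in L^\infty H^2$ with $g=(i\d_t+\Delta_A)v$, we set
$$\|v\|_{(\la)}=\la^{3/4}\|v\|_{L^\infty H^{-3/4}}+\la^{-7/4}\|v\|_{L^\infty H^{7/4}}+\|g\|_{L^1L^2}+\la^{-1}\|g\|_{L^1H^1}.$$
The next proposition is the core of the paper.

\begin{proposition}\label{block}
Let $\|v\|_{(\la)}\le1$, $[e]\le1$, and $h=(\Delta-\Delta_A)v=2iA\cdot Dv-|A|^2v$. Then
\begin{gather}
\iint\sqrt e\,\big(|v|^2+\la^{-2}|Dv|^2\big)\ls T^{1/64},\label{tri}\\
\iint(\om_\ka*e)|Dv|^2\ls\ka^2\la\quad\text{for every real }\ka>0,\label{mor}\\
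\|h\|_{L^2L^2}\ls\la^{17/32},\qquad\|v\|_{L^2L^6}\ls\la^{3/10},\qquad\|v\|_{L^4L^4}\ls\la^{1/4}.\label{lin}
\end{gather}
If $\mu\le\la$ and $\|\tilde v\|_{(\mu)}+\|\mu^{-2}\tilde\HH\tilde v\|_{(\mu)}\le1$ with respect to a second potential $\tilde A$, then
\begin{equation}\label{bil}
\iint(\om_\mu*|\tilde v|^2)|Dv|^2\ls\mu^2\la.
\end{equation}
\end{proposition}

\begin{proof}
By interpolation, $\|v\|_{L^\infty H^s}\ls\la^s$ for $-\frac34\le s\le\frac74$, and $\|v\|_{L^\infty L^\infty}\ls\la^{3/2}$. Let $\TT$ be the supremum of the left side of \eqref{tri} over $[e]\le1$. H\"older and Sobolev give $\TT\ls T\la^{3/2}$, so $\TT$ is finite.

\emph{Step 1: the Morawetz identity.} With $j=2\IM(\bar vDv)$, the equation gives
\begin{equation}\label{cons}
\begin{gathered}
\d_t|v|^2+\diver j=2\IM(\bar vg),\qquad \d_tj_k+4\d_l\RE(D_kv\overline{D_lv})-\d_k\Delta|v|^2=F_k,\\
F_k=2(\d_kA_l-\d_lA_k)j_l-2|v|^2\d_tA_k+2\RE(\bar gD_kv-\bar vD_kg).
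\end{gathered}
\end{equation}
Thus $\|F\|_{L^1L^1}\ls\la(1+\TT)$. Let $a(x)=(\ka^{-2}+|x|^2)^{1/2}$, with derivatives $a_k$, $a_{kl}$. Then $|\nabla a|\le1$, $-\Delta^2a=15\om_\ka$, and $\ka^{-2}\om_\ka\le(a_{kl})\le|x|^{-1}$ as matrices.

Differentiate $\int\!\int a_k(x-y)j_k(x)e(y)\,dx\,dy$, which is $O(\la)$, and integrate over $I$. We obtain
\begin{equation}\label{vir}
\iiint\Big(4a_{kl}\RE(D_kv\overline{D_lv})\,e+15\om_\ka|v|^2e-a_{kl}j_k\mathsf p_l\Big)\,dx\,dy\,dt\ls\la(1+\TT).
\end{equation}
Here $v,j$ are evaluated at $x$, $e,\mathsf p$ at $y$, and the weights at $x-y$. Since $|\mathsf p|\le e$,
$$|a_{kl}j_k\mathsf p_l|\le2a_{kl}\RE(D_kv\overline{D_lv})\,e+\tfrac12|x-y|^{-1}|v|^2e.$$
The last term contributes $O(\la)$ by Hardy's inequality. Hence
\begin{equation}\label{mor0}
\iint(\om_\ka*e)|Dv|^2\ls\ka^2\la(1+\TT).
\end{equation}

\emph{Step 2: the magnetic terms.} Let $A_\ka$, $\ka\in2^{\mathbb Z}$, be the homogeneous dyadic pieces of $A$. We have $|A_\ka|^2\ls\ka^{-2}\om_\ka*e_A$, so we can apply \eqref{mor0} for $\la^{-1}\le\ka\le\la^5$. For the other pieces use $\|A_{<1/\la}\|_\infty\ls\la^{-1/2}$, $\|A_{>\la^5}\|_4\ls\la^{-5/4}$ and $\|Dv\|_4\ls\la^{7/4}$. This gives
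$$\|A\cdot Dv\|_{L^2L^2}\ls\la^{1/2}\log(2\la)(1+\TT)^{1/2}.$$
Put $\mathcal L=\|h\|_{L^2L^2}$. By Lemma \ref{KT}, $\||A|^2v\|_{L^2L^2}\ls\|v\|_{L^2L^6}\ls(1+\mathcal L)^{1/2}$. Therefore
\begin{equation}\label{L}
\|v\|_{L^2L^6}^2\ls1+\mathcal L\ls\la^{17/32}(1+\TT)^{1/2}.
\end{equation}

\emph{Step 3: the bound on $\TT$.} Set $v_\nu=P_\nu v$ and $\theta_\nu=\min\{(\nu/\la)^{3/4},(\la/\nu)^{7/4}\}$, so that $\|v_\nu\|_{L^\infty L^2}\ls\theta_\nu$. Define $\tau_\nu^2=\iint(\om_\nu*e)^{1/2}|v_\nu|^2$. By \eqref{loc},
\begin{equation}\label{tau}
\iint\sqrt e\,\big(|v|^2+\la^{-2}|\nabla v|^2\big)\ls\Big(\sum_\nu(1+\nu/\la)\tau_\nu\Big)^2.
\end{equation}

Cut $I$ into intervals $I'$ of length between $1/(2\nu)$ and $1/\nu$. If $T<1/\nu$, take $I'=I$. Since $|\d_t(\om_\nu*e)|\ls\nu\,\om_\nu*e+\om_\nu*|\mathsf q|$, Gr\"onwall's inequality gives
$$V_{I'}^2:=\sup_{I'}\om_\nu*e\ls\om_\nu*e(t)+\int_{I'}\om_\nu*|\mathsf q|\qquad\text{for }t\in I'.$$
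Fix a Schwartz function $\chi\ge0$ with $\int\chi^3=1$ and Fourier support in $|\xi|\le\frac18$. Put $\chi_y=\chi(\cdot-y)$ and $b_{I'}(y)=\|\chi_yV_{I'}\|_2$. Then
$$\tau_\nu^2\le\sum_{I'}\int b_{I'}(y)\,\|\chi_yv_\nu\|_{L^4_xL^2_{I'}}^2\,dy,\qquad b_{I'}^2\ls\om_1*e(t)+\int_{I'}\om_1*|\mathsf q|\ls1.$$
The bound on $b_{I'}$ yields
$$Z_\nu^2:=\sum_{I'}\int b_{I'}(y)^2\|\chi_yv_\nu\|_{L^2_{I'}L^2}^2\,dy\ls\iint(\om_1*e)|v_\nu|^2+\nu^{-1}\theta_\nu^2.$$
Using \eqref{loc}, \eqref{mor0} with $\ka=1$, and $\|Av\|_2\ls\la^{1/2}$, we conclude that
$$Z_\nu\ls\min\big\{\theta_\nu,\ \la^{1/2}\nu^{-1}(1+\TT)^{1/2}\big\}.$$

Now $(i\d_t+\Delta)(\chi_yv_\nu)=h_y+\chi_yP_\nu g$, where $h_y=\chi_yP_\nu h+2\nabla\chi_y\cdot\nabla v_\nu+v_\nu\Delta\chi_y$. We have $\int\|h_y\|_{L^2L^2}^2dy\ls\mathcal L^2+\nu^2T\theta_\nu^2$. Apply the second part of Lemma \ref{KT} on each $I'$, and then Cauchy-Schwarz in $(I',y)$:
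$$\tau_\nu^2\ls\nu^{-1/2}Z_\nu\big(\nu T^{1/2}\theta_\nu+\mathcal L\big)+\nu^{-1/2}\min(1,\la/\nu)^2.$$
The last term accounts for $P_\nu g$ and for the case $T<1/\nu$. Bernstein's inequality also gives $\tau_\nu^2\ls T\nu^{3/2}\theta_\nu^2$, so we may replace $\nu^{-1/2}$ in that term by $T^{1/8}\nu^{-1/4}$. In the product $Z_\nu\mathcal L$, use the two bounds on $Z_\nu$ with exponents $\frac78$ and $\frac18$. With \eqref{L} we get
\begin{align*}
\tau_\nu^2\ls{}&(1+\TT)^{9/16}\Big(T^{1/2}(\la/\nu)^{1/2}\theta_\nu+\la^{-1/32}(\la/\nu)^{5/8}\theta_\nu^{7/8}\Big)\\
&+T^{1/8}\nu^{-1/4}\min(1,\la/\nu)^2.
\end{align*}
Both $(\la/\nu)^{1/2}\theta_\nu$ and $(\la/\nu)^{5/8}\theta_\nu^{7/8}$ are at most $\min\{(\nu/\la)^{1/32},(\la/\nu)^{69/32}\}$. Hence the sum in \eqref{tau} converges. To pass from $\nabla v$ to $Dv$, note that
$$\la^{-2}\iint\sqrt e\,|Av|^2\ls\la^{-2}\int\|v\|_6\|v\|_\infty\,dt\ls\la^{-1/2}\|v\|_{L^2L^6}.$$
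Altogether, $\TT\ls(T^{1/8}+\la^{-1/32})(1+\TT)^{9/16}$, and so $\TT\ls1$. This proves \eqref{tri} for $\la\ge T^{-1/2}$. For smaller $\la$ use $\TT\ls T\la^{3/2}$. Now \eqref{mor0} and \eqref{L} give \eqref{mor} and the first two bounds in \eqref{lin}.

\emph{Step 4: two Schr\"odinger densities.} Suppose for now only that $\|\tilde v\|_{(\mu)}\le1$. The derivation of \eqref{vir} did not use $|\mathsf p|\le e$, so it applies to $e=|\tilde v|^2$, $\mathsf p=\tilde j$. Add the same inequality with $v$ and $\tilde v$ exchanged. The coefficient of $4a_{kl}$ becomes
$$\RE(D_kv\overline{D_lv})|\tilde v|^2+|v|^2\RE(\tilde D_k\tilde v\overline{\tilde D_l\tilde v})-\tfrac12j_k\tilde j_l.$$
On a unit vector $\theta$, this form is at least $(|\tilde v||\theta\cdot Dv|-|v||\theta\cdot\tilde D\tilde v|)^2$. So it is non-negative, and its trace is at least $\frac12|\tilde v|^2|Dv|^2-|v|^2|\tilde D\tilde v|^2$. It follows that
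\begin{gather}
\iint(\om_\ka*|v|^2)|\tilde v|^2\ls\la,\label{IM}\\
\iint(\om_\mu*|\tilde v|^2)|Dv|^2\ls\mu^2\la+\iint(\om_\mu*|v|^2)|\tilde D\tilde v|^2.\notag
\end{gather}
Taking $\tilde v=v$ and $\ka\to\infty$ in \eqref{IM} gives the $L^4L^4$ bound. For $W=\om_\mu*|v|^2$ we have $|\nabla W|\ls\mu W$, so integration by parts gives
$$\int W|\tilde D\tilde v|^2\ls\mu^2\int W\big(|\tilde v|^2+|\mu^{-2}\tilde\HH\tilde v|^2\big).$$
Applying \eqref{IM} to both terms proves \eqref{bil}.
\end{proof}

We now split a general solution into pieces of this kind, using functions of $\HH$. Let $\mathcal S_\la$ be the set of operators
$$\Psi=\sum_{b=1}^5\big(\alpha_bR_\la^b+\beta_bR_{\la/2}^b\big),\qquad|\alpha_b|,|\beta_b|\le1,$$
subject to $\sum_b(\alpha_b+\beta_b)=0$ when $\la\ge2$. Define $c_\la(u)=\sup_{\Psi\in\mathcal S_\la}\|\Psi u\|_{(\la)}$.

\begin{proposition}\label{LP}
There is $T_0=T_0(\MM)>0$ such that the following holds for $T\le T_0$. Let $m>0$ satisfy $(z/z')^{1/8}\le m(z')/m(z)\le(z'/z)^{9/8}$ for $1\le z\le z'$. If $u\in L^\infty L^2$, $F=(i\d_t+\Delta_A)u\in L^1H^{-1/8}$ and $t_0\in I$, then
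\begin{equation}\label{env}
\|m(\la)c_\la(u)\|_{\ell^2}\ls\|m(\DD)u(t_0)\|_2+\|m(\DD)F\|_{L^1L^2}.
\end{equation}
If $F\in L^1L^2$, then $\frac d{dt}\|u\|_2^2=2\IM(F,u)$.
\end{proposition}

\begin{proof}
By the resolvent identity, $R_\la$ is $C^1$ in time as an operator from $L^2$ to $H^1$, and $\d_tR_\la=-2i\la^{-2}R_\la(\d_tA\cdot D)R_\la$. Also $(i\d_t+\Delta_A)\Psi u=\Psi F+i(\d_t\Psi)u$. Each $c_\la=c_\la(u)$ is finite by \eqref{res}.

Let $\zeta_\la$ be the largest of the quantities $\|(\d_tR_{\la'}^b)u\|_{L^1L^2}+\la^{-1}\|(\d_tR_{\la'}^b)u\|_{L^1H^1}$, for $b\le5$ and $\la'\in\{\la,\la/2\}$. By \eqref{res} and H\"older's inequality,
\begin{equation}\label{com}
\zeta_\la\ls T^{1/2}\la^{-5/4}\max_{b,\la'}\Big(\iint|\d_tA|\,|DR_{\la'}^bu|^2\Big)^{1/2}\ls T^{1/2}\la^{-5/4}\sum_{\ka\le\la}\ka c_\ka.
\end{equation}
In the last step we wrote $R^b_{\la'}=R^b_{1/2}+\sum_{1\le\ka\le\la'}(R^b_\ka-R^b_{\ka/2})$ and used \eqref{tri}.

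Let $\Gamma(\la,z)=\min\{(z/\la)^{5/4},(\la/z)^{1/4}\}$, and let $\Gamma$ also denote the operator on sequences with kernel $\Gamma(\la,\ka)$. Then \eqref{com} gives $\zeta\ls T^{1/2}\Gamma c$. Put
$$d_\la=\|\Gamma(\la,\DD)u(t_0)\|_2+\|\Gamma(\la,\DD)F\|_{L^1L^2},\qquad n_\la=\|Q_\la u\|_{L^\infty L^2},$$
where $Q_1=R_1$ and $Q_\la=R_\la-R_{\la/2}$ for $\la\ge2$. The $L^2$ estimate for $Q_\la u$ gives $n\ls d+\zeta$.

Regard these operators as functions of $z=\DD\ge1$. Then $Q_\ka\ge0$, $Q_\ka\gtrsim1$ on $[\ka,2\ka]$, and $|\Psi|\ls\min(z/\la,\la/z)^2$. Hence
$$\big((\la/z)^{3/4}+(z/\la)^{7/4}\big)|\Psi|\ls\Gamma(\la,z)\ls\sum_\ka\Gamma(\la,\ka)Q_\ka,$$
and the spectral theorem yields $c\ls\Gamma n+d+\zeta$.

Since $n$ is bounded and $d_\la=O(\la^{1/8})$, this inequality and \eqref{com} bound $\sup_{\la\le\La}\la^{-1/8}c_\la$ uniformly in $\La$, if $T$ is small. We may therefore iterate $c\ls\Gamma d+T^{1/2}\Gamma^2c$ to get
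$$c\ls\sum_{k\ge0}(CT^{1/2}\Gamma^2)^k\Gamma d.$$
The operator $\Gamma$ is bounded on $\ell^2$ with weight $m$, and $\|m(\la)d_\la\|_{\ell^2}$ is controlled by the right side of \eqref{env}. This proves \eqref{env}.

If $F\in L^1L^2$, then $c$ is bounded, so $\zeta_\la\to0$. Letting $\la\to\infty$ in the $L^2$ identity for $R_\la u$ proves the last claim.
\end{proof}

From now on $T\le T_0$. Set $\|u\|_{X^s}=\|u\|_{L^\infty H^s}+\|(i\d_t+\Delta_A)u\|_{L^1H^s}$. For $-\frac18\le s\le\frac98$, Proposition \ref{LP} and the spectral theorem give
\begin{equation}\label{Xs}
\|u\|_{L^\infty H^s}\ls\|\la^sc_\la(u)\|_{\ell^2}\ls\|u(t_0)\|_{H^s}+\|(i\d_t+\Delta_A)u\|_{L^1H^s}.
\end{equation}
Let $S_\la=5R_\la^4-4R_\la^5$, $u_1=S_1u$, and $u_\la=(S_\la-S_{\la/2})u$ for $\la\ge2$, so that $u=\sum u_\la$. Define
$$u_\la^\sharp=R_\la^{-2}u_\la,\qquad U_\la=\big(\om_\la*|u_\la^\sharp|^2\big)^{1/2}.$$
For $\la\ge2$, the symbol of $S_\la-S_{\la/2}$ in the variable $\la^{-2}\HH$ vanishes to order two at zero and to order four at infinity. By partial fractions, each of $u_\la$, $u^\sharp_\la$, $\la^{-2}\HH u_\la^\sharp$ and (for $\la\ge2$) $\la^2\HH^{-1}u_\la^\sharp$ equals $C\Psi u$ for some $\Psi\in\mathcal S_\la$. By \eqref{res},
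\begin{equation}\label{maj}
|u_\la|\ls U_\la\ls(\om_\la*|u|^2)^{1/2}.
\end{equation}
For a second function $w$, possibly with another potential, $W_\la$ is defined in the same way.

\begin{proposition}\label{dyad}
Let $c_\la=c_\la(u)$. Then $\|U_\la\|_{L^\infty L^2}\ls c_\la$, and
\begin{gather}
\|U_\la\|_{L^qL^r}\ls\la^{\frac32-\frac2q-\frac3r}c_\la\qquad(4\le q,r\le\infty),\label{U1}\\
\|U_\la\|_{L^2L^6}+\la^{-1/2}\|U_\la\|_{L^2L^\infty}\ls\la^{3/10}c_\la,\label{U2}\\
\|U_\mu W_\la\|_{L^2L^2}\ls\mu\la^{-1/2}c_\mu c_\la(w)\qquad(\mu\le\la),\label{U3}\\
\|(\om_\mu*e)^{1/2}U_\la\|_{L^2L^2}\ls\min(\mu,\la)\la^{-1/2}[e]^{1/2}c_\la.\label{U4}
\end{gather}
There are functions $r_\la=r_\la(u)\ge0$ such that
\begin{equation}\label{U5}
|Du_\la|+|\nabla u_\la|\ls\la U_\la+r_\la,\qquad\|r_\la\|_{L^3L^6}\ls\la^{14/15}c_\la.
\end{equation}
Moreover, for $p<4$,
\begin{gather}
\|u\|_{L^pL^\infty}+\|u\|_{L^2W^{2/3,6}}+\|u\|_{L^{10}L^{10}}\ls_p\|u\|_{X^1},\label{U6}\\
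\|u-S_\La u\|_{L^{10}L^{10}}^{10}\ls\|u\|_{X^1}^4\sup_{\la>\La}\big(\la^{-1/2}\|U_\la\|_{L^\infty L^\infty}\big)^6.\label{U7}
\end{gather}
\end{proposition}

\begin{proof}
The $L^\infty L^2$ bound, \eqref{U1} and \eqref{U2} follow from \eqref{lin}, Young's inequality and interpolation. For $\la=1$, \eqref{U3} and \eqref{U4} are immediate. Let $\la\ge2$ and $\hat w=\la^2\HH^{-1}w^\sharp_\la$. If $V\ge0$ and $|\nabla V|\ls\la V$, integration by parts gives
$$\int V|w^\sharp_\la|^2\ls\la^{-2}\int V\big(|D\hat w|^2+|Dw_\la^\sharp|^2\big).$$
Taking $V=\om_\mu*|u^\sharp_\mu|^2$ and using \eqref{bil} proves \eqref{U3}. Taking $w=u$, $V=\om_{\min(\mu,\la)}*e$ and using \eqref{mor} proves \eqref{U4}.

With $h_\la=(\Delta-\Delta_A)u_\la$, we have
$$\nabla u_\la=\nabla G_\la*(R_\la u_\la^\sharp)-\nabla(\la^2-\Delta)^{-1}h_\la.$$
The first term is $O(\la U_\la)$. Let $r_\la$ be the modulus of the second term plus $|Au_\la|$. Then $\|r_\la\|_6\ls\|h_\la\|_2+\|U_\la\|_\infty$. Interpolating \eqref{lin} with $\|h_\la\|_{L^\infty L^2}\ls\la^{3/2}c_\la$ gives $\|h_\la\|_{L^3L^2}\ls\la^{41/48}c_\la$. Also $\|U_\la\|_{L^3L^\infty}\ls\la^{14/15}c_\la$ by \eqref{U1} and \eqref{U2}. This proves \eqref{U5}.

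The first two bounds in \eqref{U6} follow by interpolating and summing in $\la$. In particular $\|u_\la\|_{L^2W^{2/3,6}}\ls\la^{29/30}c_\la$.

Finally, let $\beta=\sup_{\la>\La}\la^{-1/2}\|U_\la\|_{L^\infty L^\infty}$ and $\Phi=\sup_\la\la^{3/4}U_\la$. Then $\|\Phi\|_{L^4L^4}\ls\|u\|_{X^1}$ by \eqref{U1}, and
$$|u-S_\La u|\ls\sum_\la\min(\beta\la^{1/2},\Phi\la^{-3/4})\ls\beta^{3/5}\Phi^{2/5}.$$
This proves \eqref{U7}, and with it the last bound in \eqref{U6}.
\end{proof}

We conclude with the estimates for the power term.

\begin{lemma}\label{quint}
Let $\UU=\sum_{\la\in\mathcal A}U_\la$, where $\mathcal A\subset[1,\La]$ and $\La\le\infty$. Set
$$K=\|\la c_\la(u)\|_{\ell^2(\mathcal A)},\qquad\eta=\sup_{\la\in\mathcal A}\min\big\{\|U_\la\|_{L^\infty L^6},\|U_\la\|_{L^{10}L^{10}}\big\}.$$
Then, for any coefficients $\alpha_\ka\ge0$,
\begin{align}
\Big\|\UU^4\sum\alpha_\ka W_\ka\Big\|_{L^1L^2}&\ls\eta^{1/6}K^{23/6}\sup_\ka\,\min(1,\La/\ka)^{1/8}\alpha_\ka c_\ka(w),\label{Q1}\\
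\Big\|\UU^4\sum\ka W_\ka\Big\|_{L^1L^2}&\ls K^4\|w\|_{L^\infty L^6}^{1/6}\|w\|_{X^1}^{5/6},\label{Q2}\\
\Big\|\UU^4\sum\alpha_\ka r_\ka(w)\Big\|_{L^1L^2}&\ls T^{2/21}K^4\sup_\ka\,\ka\alpha_\ka c_\ka(w).\label{Q3}
\end{align}
\end{lemma}

\begin{proof}
Consider a product of five factors of type $U$ or $W$, with frequencies $\la_1\le\dots\le\la_5$. Let $\varrho=\la_5/\la_1$, and let $\hat c_i$ be $\la_i$ times the corresponding $c_{\la_i}$.

Put the first factor in $L^\infty L^\infty$ and the next two in $L^4L^\infty$, and apply \eqref{U3} to the last two. This bounds the $L^1L^2$ norm by $\varrho^{-1/2}\la_5^{-1}\prod\hat c_i$.

Alternatively, put any chosen factor $j$ in $L^\infty L^6$ and the others in $L^4L^{12}$, or put it in $L^{10}L^{10}$ and the others in $L^{40/9}L^{10}$. This gives $\varrho\la_5^{-1}\eta_j\prod_{i\ne j}\hat c_i$, where $\eta_j$ is the norm of the chosen factor. The geometric mean of the two bounds, with exponents $\frac56$ and $\frac16$, is
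$$\varrho^{-1/4}\la_5^{-1}\eta_j^{1/6}\hat c_j^{5/6}\prod_{i\ne j}\hat c_i.$$
We have $\ka\le\la_5$ and $\varrho^{-1/8}\le\min(1,\La/\ka)^{1/8}$. The remaining factor $\varrho^{-1/8}$, together with two of the $\ell^2$ sequences, sums over all five frequencies. Choosing a $U$ factor gives \eqref{Q1}, and choosing the $W$ factor gives \eqref{Q2}. For \eqref{Q3}, use \eqref{U5} and $\|\UU\|_{L^7L^{12}}\ls K$.
\end{proof}

\begin{corollary}\label{small}
Given $K,\eps>0$, there are $T_1,\eta_1>0$ with the following property. Suppose that $T\le T_1$, $\|u\|_{X^1}\le K$ and, if $\gamma=5$, $\|u\|_{L^{10}L^{10}}\le\eta_1$. Then
$$\|\NN(u)\|_{L^1H^1}\le\eps,\qquad\||u|^{\gamma-1}w\|_{L^1L^2}\le\eps\|w\|_{X^0}.$$
\end{corollary}
\begin{proof}
For $\gamma=5$, combine \eqref{maj}, \eqref{U5}, \eqref{Q1} and \eqref{Q3}. For $\gamma<5$, use also $|u|^{\gamma-1}\le\delta|u|^4+C_\delta$ with $\delta$ small.
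\end{proof}

\section{Local theory}
We call a finite energy weak solution \emph{strong} if $\NN(u)\in L^1H^1$ and $\square A\in L^1L^2$. In that case $A$ is admissible with $e_A=e(A)$, and $u\in X^1$. Regular solutions are strong. In this Section we show that strong solutions are stable, and that weak solutions are strong.

\begin{proposition}\label{diff}
Let $(u,A)$ and $(u',A')$ be strong solutions on $[0,T]$, $T<\infty$. Then
$$\sup_{[0,T]}\|(u-u',A-A',\d_tA-\d_tA')\|_{M^{0,1/2}}$$
is at most $C$ times the same norm at $t=0$. The constant depends only on $T$ and on the norms of the solutions in $L^\infty M^{1,1}$, of $\NN$ in $L^1H^1$, and of $\square A,\square A'$ in $L^1L^2$.
\end{proposition}

\begin{proof}
By \eqref{U6}, it is enough to work on a short interval where Corollary \ref{small} applies to $u$ and $u'$ with a small $\eps$. Let $w=u-u'$ and $B=A-A'$, and let $\delta_0$ be the norm of the difference at the left endpoint. Using $\PP\nabla=0$, we find
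\begin{gather*}
(i\d_t+\Delta_A)w=2iB\cdot D'u'+|B|^2u'+\NN(u)-\NN(u'),\\
\square B=\PP j,\qquad j=2\IM\big(\bar w(Du+D'u')\big)-2B\RE(\bar u'u).
\end{gather*}
For $\mu\ge2$, let $e_\mu=e(P_\mu B)$, $\beta_\mu^2=[e_\mu]/\mu$ and $\Theta_\mu=(\om_\mu*e_\mu)^{1/2}$. Put
$$\mathcal W=\|w\|_{X^0},\qquad\mathcal B=\|P_1(B,\d_tB)\|_{L^\infty L^2}+\|\beta_\mu\|_{\ell^2}.$$
The quantity $\mathcal B$ is finite because $\square B\in L^1L^2$. It controls $(B,\d_tB)$ in $L^\infty\Sigma^{1/2}$, and hence $B$ in $L^\infty L^3$.

By \eqref{U5}, $|Du|+|D'u'|\ls Y+r$, where $Y=\sum\la(U_\la+U'_\la)$ and $\|r\|_{L^2L^6}\ls1$. By \eqref{U4},
$$\|\Theta_\mu Y\|_{L^2L^2}\ls\mu\beta_\mu\tilde c_\mu,\qquad\tilde c_\mu=\sum_\la\min(\mu/\la,\la/\mu)^{1/2}\la\big(c_\la(u)+c_\la(u')\big),$$
and $\|\tilde c\|_{\ell^2}\ls1$. Since $|P_\mu B|\ls\mu^{-1}\Theta_\mu$, we get $\|B\cdot D'u'\|_{L^2L^2}\ls\mathcal B$. Also $\||B|^2u'\|_2\le\|B\|_3\|B\|_6\|u'\|_\infty$. Thus $\mathcal W$ is finite, and
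$$\mathcal W\ls\delta_0+T^{1/2}\mathcal B+(\eps+T)\mathcal W.$$

Next write $j=j_1+j_2$, with $|j_1|\ls|w|Y$ and $|j_2|\ls|w|r+|Buu'|$. Then
$$\|j_2\|_{L^1H^{-1/2}}\ls\|j_2\|_{L^1L^{3/2}}\ls T^{1/2}(\mathcal W+\mathcal B).$$
For $\mu\ge2$ the kernel of $\PP P_\mu$ is $O(\om_\mu)$. So the source $\mathsf q_\mu=2\d_tP_\mu B\cdot\PP P_\mu j$ of $e_\mu$ satisfies
$$\|\mathsf q_\mu\|_{L^1L^1}\ls T^{1/2}\mathcal W\,\mu\beta_\mu\tilde c_\mu+\mu^{1/2}\beta_\mu\|P_\mu j_2\|_{L^1L^2}.$$
We have $\mu\beta_\mu^2\le\|e_\mu(\inf I)\|_1+2\|\mathsf q_\mu\|_{L^1L^1}$. Solve this for $\beta_\mu$ and sum in $\ell^2$. For the low frequencies use $\|P_1j\|_2\ls\mathcal W+\mathcal B$. We obtain $\mathcal B\ls\delta_0+T^{1/2}(\mathcal W+\mathcal B)$. Hence $\mathcal W+\mathcal B\ls\delta_0$.
\end{proof}

\begin{proposition}\label{weak}
Let $(u,A)$ be a finite energy weak solution on $[0,T]$. If $\gamma=5$, assume that $u(t)\to u(0)$ in $H^1$ as $t\downarrow0$. Then $(u,A)$ is strong on some interval $[0,T']$, $T'>0$.
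\end{proposition}

\begin{proof}
We shrink $T$ freely, and constants may depend on the solution. The first step adapts the proof of \cite[Proposition 3.1]{AMS}.

\emph{Step 1: $u\in L^2W^{s,6}$ for all $s<\frac12$.} By \eqref{cur}, $\PP J\in L^\infty W^{4/q-1,p}$ for $2<q\le3$. Then \eqref{wave} with $\sigma=2/q$ gives $A\in L^2L^r$ for all $6\le r<\infty$. So $h=2iA\cdot\nabla u+|A|^2u+\phi u$ satisfies $\|P_\ka h\|_{L^2L^2}\ls_\eps\ka^\eps$.

Given $\delta>0$, for small $T$ and all $\nu$ we have
$$|u|^{\gamma-1}+|P_{\le\nu}u|^{\gamma-1}\le V_\nu+C_\delta,\qquad\|V_\nu\|_{L^\infty L^{3/2}}\le\delta.$$
For $\gamma<5$ this follows from Young's inequality. For $\gamma=5$ it holds because $u(t)$ is close in $L^6$ to a fixed bounded function.

Let $y_\nu=\|P_{>\nu}u\|_{L^2L^6}$. Apply Lemma \ref{KT} to $P_\ka u$ for $\ka>\nu$, with $g=P_\ka f(u)$, and sum the squares by Littlewood-Paley theory. In doing so, split $f(u)$ into $f(u)-f(P_{\le\nu}u)$, which is $O((V_\nu+C_\delta)|P_{>\nu}u|)$, and $f(P_{\le\nu}u)$, whose gradient is $O((V_\nu+C_\delta)|\nabla P_{\le\nu}u|)$. The result is
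$$y_\nu\le C_{\delta,\eps}\nu^{-1/2+\eps}+C\delta\sum_{\ka\le\nu}(\ka/\nu)y_\ka.$$
For a fixed small $\delta$, this gives $y_\nu\ls_\eps\nu^{-1/2+\eps}$, as claimed. In particular $u\in L^2L^r$ for all $2\le r<\infty$. Since $u\in L^\infty L^6$, H\"older's inequality gives $\NN(u)\in L^1H^{-1/32}$.

\emph{Step 2: $A$ is admissible.} By Step 1 and \eqref{cur}, $\PP J\in L^2W^{2/5,3/2}$. Write $A=A^0+A^1$, where $A^0$ is a free wave and $A^1$ has zero data. By \eqref{wave},
$$\|\nabla_{t,x}P_\mu A^1\|_{L^\infty L^2}+\mu^{-1/3}\|\d_tP_\mu A^1\|_{L^6L^3}\ls\mu^{1/3}\|P_\mu\PP J\|_{L^{6/5}L^{3/2}}\ls\mu^{-1/15}.$$
Hence $[e(P_\mu A^1)]\ls\mu^{-2/15}$, and we may take $e_A=2e(A^0)+C\sum_\mu\mu^{1/15}e(P_\mu A^1)$. This fixes $\MM$.

\emph{Step 3: $\NN(u)\in L^1H^1$.} Define
$$m_\La(z)=\min(z,\La^{9/8}z^{-1/8}),\qquad n_\La=1+\|m_\La(\DD)\NN(u)\|_{L^1L^2}.$$
Step 1 gives $n_\La\ls\La^{33/32}$, so $n_\La^*=\sup_{\ka\ge\La}(\La/\ka)^{17/16}n_\ka$ is finite. Cut $[0,T]$ into $O(n_\La)$ intervals, on each of which $\|m_\La(\DD)\NN(u)\|_{L^1L^2}\le1$. By \eqref{env}, on each of them
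\begin{equation}\label{piece}
\|m_\La(\la)c_\la(u)\|_{\ell^2}\ls1.
\end{equation}

Fix a new $\delta>0$. If $\gamma<5$, let $\vartheta=\delta$ and $\La_0=1$. If $\gamma=5$, let $\vartheta=1$, and choose $T$ small and $\La_0$ large so that $\|U_\la\|_{L^\infty L^6}\le\delta$ for $\la>\La_0$. This is possible because $\|U_\la(t)\|_6\ls\|u(t)-u_*\|_{H^1}+\la^{-1}\|u_*\|_{H^2}$ for any $u_*\in H^2$.

For $\La\ge\La_0$, put $\UU=\sum_{\La_0<\la\le\La}U_\la$ and $\VV=\sum_{\la>\La}U_\la$. Then
$$|S_\La u|^{\gamma-1}\ls C_\delta+\vartheta\UU^4,\qquad|u|^{\gamma-1}\ls C_\delta+\vartheta(\UU^4+\VV^4).$$
We estimate $f(S_\La u)$ in $H^1$, and $f(u)-f(S_\La u)$ in $L^2$ and in $L^{24/13}\subset H^{-1/8}$. This gives
$$n_\La\ls C_\delta+\vartheta\Big\|\UU^4\Big(\sum_\ka\min(\ka,\La)U_\ka+\sum_{\ka\le\La}r_\ka\Big)\Big\|_{L^1L^2}+\vartheta\La^{9/8}\|\VV\|_{L^5L^{120/13}}^5.$$
By \eqref{Q1}, \eqref{Q3} and \eqref{piece}, the middle term is $O((\delta^{1/6}+T^{2/21})n_\La)$. By \eqref{U1}, and \eqref{piece} with $\ka$ in place of $\La$,
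$$\vartheta\|U_\ka\|_{L^5L^{120/13}}^5\le\vartheta\|U_\ka\|_{L^\infty L^6}\|U_\ka\|_{L^4L^{32/3}}^4\ls\delta\ka^{-9/8}n_\ka\qquad(\ka>\La).$$
So the last term is $O(\delta n_\La^*)$. For small $\delta$ and $T$ we obtain $n_\La\le C_\delta+\frac12n_\La^*$ for all $\La\ge\La_0$, and therefore $n^*_\La\le2C_\delta$.

Letting $\La\to\infty$ gives $\NN(u)\in L^1H^1$. Then $u\in L^2L^\infty$ by \eqref{U6}, and so $J\in L^2L^2$.
\end{proof}

\section{Global well-posedness}
In this Section we bound regular solutions in terms of their charge and energy, and then prove Theorem \ref{main}. The critical case needs a lemma saying that a concentrated linear wave cannot refocus in a short time.

Let $A_n$ be potentials of regular solutions on $[0,T_n]$, admissible with a common $\MM$, and let $T_n\to0$. A \emph{frame} is a sequence $(t_n,x_n,\la_n)\in[0,T_n]\times\R^3\times(0,\infty)$. Rescaling in a frame is the map $g\mapsto\la_n^{-1/2}g(t_n+t/\la_n^2,x_n+x/\la_n)$, and gradients are rescaled accordingly. Two frames are \emph{equivalent} if
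$$|\log(\la_n/\la'_n)|+\la_n^2|t_n-t_n'|+\la_n|x_n-x_n'|$$
is bounded, and \emph{orthogonal} if it tends to infinity. The rescaled potentials $\la_n^{-1}A_n(t_n+t/\la_n^2,x_n+x/\la_n)$ are $O(\la_n^{-1/2})$ in $L^\infty\dot H^1$.

We shall also use the following identity. If $(i\d_t+\Delta_A)v=F$ and $(i\d_t+\Delta_A)\psi=0$, with $v,\psi\in CH^2$ and $F\in CH^1$, then
\begin{equation}\label{pair}
\frac d{dt}(Dv,D\psi)=2i(\d_tA\cdot Dv,\psi)-i(DF,D\psi).
\end{equation}
By \eqref{U6}, the first term on the right contributes $O(T^{1/2}\|v\|_{L^\infty H^1}\|\psi\|_{X^1})$.

\begin{lemma}\label{ext}
Fix a frame with $\la_n\to\infty$, and $\varphi$ with $\hat\varphi\in C_c^\infty(\R^3\setminus\{0\})$. Let $\psi_n$ solve $(i\d_t+\Delta_{A_n})\psi_n=0$, with rescaled value $\varphi$ at time $t_n$. Then $\|\psi_n\|_{X^1}\ls1$, and:
\begin{itemize}
\item[(a)] if $\la_n^2(t_n'-t_n)\to\tau\in\R$, the rescaled $D\psi_n(t_n')$ tends to $\nabla e^{i\tau\Delta}\varphi$ in $L^2$;
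\item[(b)] rescaled in any orthogonal frame $(t'_n,x'_n,\la'_n)$, $\psi_n(t_n')$ tends weakly to $0$ in $\dot H^1$;
\item[(c)] if $\la_n^2|t_n'-t_n|\to\infty$, then $\|\psi_n(t_n')\|_6\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{Xs}, $\|\psi_n\|_{X^s}\ls\la_n^{s-1}$ for $-\frac18\le s\le\frac98$. In (a), weak convergence follows from the rescaled equation, and the norms converge by \eqref{pair}.

For (b) we may pass to subsequences. If $\la_n'/\la_n$ tends to $0$ or $\infty$, use the bound above with $s=0$ or $s=\frac98$. Otherwise we may assume $\la_n'=\la_n$. Let $\Phi\in L^2$ be a weak limit of the rescaled $\psi_n(t_n')$. Let $\psi'_n$ be the linear solution attached to the primed frame and to a function $\varphi'$ of the same class as $\varphi$.

Put $g_n=\la_n\psi_n$ and $g_n'=\la_n\psi_n'$. The number $z_n=(g_n,g_n')$ does not depend on time, and tends to $(\Phi,\varphi')$. Let $\Pi_n(t)=2(-iDg_n,g'_n)$. Both $g_n$ and $g'_n$ satisfy $c_\ka\ls\min\{(\ka/\la_n)^{1/8},(\la_n/\ka)^{9/8}\}$. So \eqref{tri} and the polarized momentum identity in \eqref{cons} give
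$$\Pi_n(t)=\Pi_n(t_n')+O(T_n^{1/64}\la_n)=\la_n\big(2(\Phi,-i\nabla\varphi')+o(1)\big)$$
uniformly in $t$.

Next, test the polarized continuity equation against $x-x_n'$. This is justified by a cut-off, since the flux is integrable and $g_n\bar g_n'$ decays rapidly at the times $t_n$ and $t'_n$. We get
$$(x_n'-x_n)z_n+O(\la_n^{-1})=\int_{t_n}^{t_n'}\Pi_n\,dt.$$
Set $(y_n,s_n)=(\la_n(x_n'-x_n),\la_n^2(t_n'-t_n))$, and let $(y,s)\ne0$ be a limit of $(y_n,s_n)/|(y_n,s_n)|$. Since $|(y_n,s_n)|\to\infty$, it follows that $y(\Phi,\varphi')=2s(\Phi,-i\nabla\varphi')$ for every $\varphi'$. Thus $(y-2s\xi)\hat\Phi=0$, and $\Phi=0$.

Finally, a bounded sequence in $\dot H^1$ whose rescaled translates all tend weakly to $0$ converges to $0$ in $L^6$ \cite{Ger}. So (b) implies (c).
\end{proof}

\begin{proposition}\label{apriori}
Let $\gamma\in(1,5]$ and $E>0$. There are $T(E),K(E)>0$ such that every regular solution on an interval of length $T\le T(E)$, with $\mathcal Q+\mathcal E\le E$, satisfies $\|u\|_{X^1}\le K(E)$ and $\|\square A\|_{L^1L^2}\le1$.
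\end{proposition}

\begin{proof}
Here $c,C>0$ depend only on $E$ and $\gamma$. Conservation gives $\|u\|_{L^\infty H^1}\le C$. By \eqref{U6}, $\|\square A\|_{L^1L^2}\ls T^{1/2}\|u\|_{X^1}$. So by a continuity argument we may assume $\|\square A\|_{L^1L^2}\le2$, which fixes $\MM$ in terms of $E$.

Corollary \ref{small} and another continuity argument give $\|u\|_{X^1}\le C$ on every interval of length at most $T_1$, provided, if $\gamma=5$, that $\|u\|_{L^{10}L^{10}}\le\eta_1$ there. This settles $\gamma<5$.

For $\gamma=5$ it remains to bound $\|u\|_{L^{10}L^{10}}$ for small $T$. Fix an integer $N$. Suppose that there are solutions $(u_n,A_n)$ as above on $[0,T_n]$, with $T_n\to0$ and $\|u_n\|^{10}_{L^{10}L^{10}}=N\eta_1^{10}$. It suffices to show that $N\le C$. Cut $[0,T_n]$ into intervals $I_n^1,\dots,I^N_n$ on which the $L^{10}L^{10}$ norm is $\eta_1$. Note that $\|u_n\|_{X^1}\le CN$.

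\emph{Step 1: bubbles.} On $I_n^j$ we have $\|S_\La u_n\|_{L^{10}L^{10}}\ls|I_n^j|^{1/10}\La^{1/5}$. This is at most $\eta_1/2$ for $\La\approx c|I_n^j|^{-1/2}$. By \eqref{U7} and \eqref{maj}, there are frames with
$$t_n^j\in I_n^j,\qquad(\la_n^j)^2|I_n^j|\ge c,\qquad(\om_{\la_n^j}*|u_n(t_n^j)|^2)(x_n^j)\ge c\la_n^j.$$
In particular $\la_n^j\to\infty$. Along a subsequence, any two of these frames are equivalent or orthogonal.

Rescaled in the $j$-th frame, $u_n$ is bounded in $L^\infty\dot H^1$, and $\d_tu_n$ is bounded in $L^\infty H^{-1}_{loc}$. The rescaled magnetic and electric potentials tend to zero. So a subsequence converges in $L^2_{loc}$, locally uniformly in time, to a solution $v^j$ of $(i\d_t+\Delta)v=|v|^4v$. It is defined on the limit $I^j$ of the rescaled intervals $[0,T_n]$, and $\int\om_1|v^j(0)|^2\ge c$.

By Fatou's lemma, $|v^j|^4v^j\in L^1\dot H^1$. Hence $v^j\in C\dot H^1$, and $e^{-it\Delta}v^j(t)$ has a limit $v_-^j$ in $\dot H^1$ as $t\to\inf I^j$. Theorem \ref{NLS} and the conservation of energy give
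$$\|v^j\|_{L^{10}(I^j\times\R^3)}\le C,\qquad\|\nabla v^j_-\|_2\ge c.$$

\emph{Step 2: each equivalence class has at most $C$ frames.} Since $|\frac d{dt}\int\om_1|v^j|^2|\le C$, the $L^{10}$ norm of $v^j$ over the limit of the rescaled $I_n^j$ is at least $c$. Equivalent frames yield the same solution up to scaling and translation, and the corresponding intervals have disjoint interiors. The claim follows from the bound on $\|v^j\|_{L^{10}}$.

\emph{Step 3: there are at most $C$ classes.} Take one index $j$ in each class. Choose $\varphi^j$ as in Lemma \ref{ext}, with $\|\nabla\varphi^j\|_2=1$ and $|(\nabla v_-^j,\nabla\varphi^j)|\ge c$. Let $\psi_n^j$ be the corresponding linear solutions. By \eqref{pair} and Lemma \ref{ext}(b),
$$(D\psi_n^j,D\psi_n^k)(0)=(D\psi_n^j,D\psi_n^k)(t_n^k)+o(1)\to\delta_{jk}.$$
We claim that
\begin{equation}\label{incoming}
(Du_n,D\psi_n^j)(0)\to(\nabla v_-^j,\nabla\varphi^j).
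\end{equation}
If $\inf I^j$ is finite, this follows from Lemma \ref{ext}(a). Otherwise, the pairing at rescaled time $\tau\le0$ tends to $(\nabla v^j(\tau),\nabla e^{i\tau\Delta}\varphi^j)$. By a diagonal argument, there are $s_n\ge0$ with $(\la^j_n)^2(s_n-t^j_n)\to-\infty$ such that the pairing at time $s_n$ tends to the right side of \eqref{incoming}. By \eqref{pair}, \eqref{Q2} and \eqref{Q3}, the pairing changes on $[0,s_n]$ by at most
$$C_{N,\varphi^j}\Big(T_n^{2/21}+\|\psi_n^j\|_{L^\infty([0,s_n];L^6)}^{1/6}\Big).$$
This tends to zero by Lemma \ref{ext}(c), which proves \eqref{incoming}.

Since $\|Du_n(0)\|_2^2\le E$, Bessel's inequality bounds the number of classes by $E/c^2$. With Step 2, this gives $N\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Regular solutions.} Consider a maximal regular solution. By Proposition \ref{apriori} and \eqref{U6}, its interval of existence splits into intervals $I_k=[t_k,t_{k+1}]$, with $k\ls1+t_k$, on which $\|u\|_{X^1}\ls1$ and Corollary \ref{small} applies with a small $\eps$.

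On $I_k$, \eqref{cur} and \eqref{U6} give $\|\PP J\|_{L^2W^{2/3,3/2}}\ls1$. Apply \eqref{wave} to the Duhamel term, and recall that free waves preserve $\|(\nabla A,\d_tA)\|_{H^{1/3}}$. Since $\|A(t)\|_2\ls1+t$, we obtain on $I_k$
$$\|(A,\d_tA)\|_{L^\infty\Sigma^{4/3}}+\|\d_tA\|_{L^6L^3}\ls1+k.$$

As in \cite{Kat,AMS}, we differentiate the equation in time. The function $w=\d_tu$ solves
$$(i\d_t+\Delta_A)w=2i\d_tA\cdot Du+(\d_t\phi)u+\phi w+\d_tf(u).$$
Because $\RE(\HH u,f(u))\ge0$, we have $\|u\|_{H^2}\ls1+\|w\|_2$. Let $Y=1+\|w\|_{X^0}$ on $I_k$. Summing \eqref{lin} over the pieces $u_\la$ gives $\|(\Delta-\Delta_A)u\|_{L^2L^2}\ls1$. Apply Lemma \ref{KT} to $P_\nu\nabla u$, with $g=P_\nu\nabla\NN(u)$, and sum the squares. This yields $\|Du\|_{L^2L^6}\ls Y^{1/2}$, and so
$$\|\d_tA\cdot Du\|_{L^1L^2}\ls(1+k)Y^{1/2}.$$
Also $\|\phi\|_\infty\ls1$ and $\|\d_t\phi\|_3\ls\|J\|_{3/2}\ls1$. Corollary \ref{small} now gives
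\begin{equation}\label{Y}
Y\ls\|w(t_k)\|_2+(1+k)^2.
\end{equation}
Iterating \eqref{Y} and using Theorem \ref{LWP}, we find that the solution is global and grows at most exponentially.

Now let $\gamma<5$. Since $\|w\|_{H^{-1}}\ls1$, we have $\|S_\La w\|_2\ls\La$. By \eqref{U3} and \eqref{U6}, $\|uw\|_{L^2L^2}\ls\La+\La^{-1/3}Y$. Choosing $\La\approx Y^{3/4}$ gives $\|uw\|_{L^2L^2}\ls Y^{3/4}$. Let $\theta=\frac14\min(\gamma-1,5-\gamma)$, and define $p\in(0,4)$ by $\gamma-1=2\theta+p(1-\theta)$. Then
$$\iint|u|^{\gamma-1}|w|^2\le\|uw\|_{L^2L^2}^{2\theta}\big(\|u\|_{L^pL^\infty}^pY^2\big)^{1-\theta}\ls Y^{2-\theta/2}.$$
The term $\phi w$ drops out of the $L^2$ identity for $w$. With \eqref{Y}, that identity shows that $y_k=1+\|w(t_k)\|_2^2$ satisfies
$$y_{k+1}\le y_k+C(1+k)^5y_k^{1-\theta/4}.$$
Hence $y_k\ls(1+k)^{24/\theta}$. By \eqref{Y} and Theorem \ref{LWP}, this proves (iv) for the regular solution.

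\emph{Finite energy solutions.} Approximate a datum in $M^{1,1}$ by data in $M^{2,2}$. By Propositions \ref{apriori} and \ref{diff}, the regular solutions are bounded in $L^\infty M^{1,1}$ and converge in $C([0,T];M^{0,1/2})$, for every $T$. By Fatou's lemma the limit is a strong solution, with bounds depending only on $T$ and the size of the datum. It conserves the charge, and $\mathcal E(t)\le\mathcal E(0)$.

The system is reversible. The solution constructed backwards from time $t$ is the same one, by Proposition \ref{diff}. Hence $\mathcal E(t)=\mathcal E(0)$. Assertion (iii) follows from \eqref{U6}, since $\|J\times\operatorname{curl}A\|_1\ls\|u\|_\infty\|Du\|_2\|\nabla A\|_2$ and $|u|^2,\d_tA,\nabla\phi\in L^\infty L^2$.

For continuity we use the following observation. Suppose that $Z_n\rightharpoonup Z$ in $M^{1,1}$, that the components $u_n,A_n$ converge in $L^2$, and that $\limsup\mathcal E(Z_n)\le\mathcal E(Z)$. Every term of $\mathcal E$ is weakly lower semicontinuous, so every term converges. Hence $\nabla A_n$, $\d_tA_n$ and $\nabla_{A_n}u_n$ converge in $L^2$, and $Z_n\to Z$ in $M^{1,1}$.

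Apply this to the values, at times $t_n\to t$, of solutions whose data converge in $M^{1,1}$. The hypotheses hold by Proposition \ref{diff} and the conservation of energy. This proves continuity in time and (ii).

\emph{Uniqueness.} Consider a weak solution as in (i). Let $[0,t_1]$ be the largest interval on which it agrees with the solution just constructed. This interval is closed by weak continuity. Suppose that $t_1<T$. If the weak solution satisfies the energy inequality, then $\mathcal E(t)\le\mathcal E(0)=\mathcal E(t_1)$, so it is strongly continuous at $t_1$ by the observation above. In all cases, therefore, Proposition \ref{weak} applies at $t_1$. Proposition \ref{diff} then shows that the two solutions agree beyond $t_1$, a contradiction.
\end{proof}

\end{document}
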